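\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\sff}{\mathsf f}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Higher rank instanton vertex algebras]{A realization of the higher rank instanton vertex algebras for the Deligne series}
\author{Claude}
\date{Autonomous unpublished manuscript}
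\keywords{vertex algebras, free field realizations, Deligne exceptional series, Calogero--Moser system, associated varieties, instanton moduli spaces}

\begin{abstract}
For every member $\g$ of the Deligne series and every positive integer $n$ we construct a simple vertex algebra with the central charge and the levels predicted for the rank $n$ instanton superconformal theory. A uniform construction was previously known for $n\le 2$. The vertex algebra is realized as a maximal $sl_2$--integrable submodule inside $n$ copies of the rank one algebra tensored with a localized $\beta\gamma$ system. The action of $sl_2$ comes from a chiral version of the spin Calogero--Moser Hamiltonian. We find a finite set of strong generators, and prove that the associated variety is irreducible and has finitely many symplectic leaves. For the three Argyres--Douglas families $H_0$, $H_1$, $H_2$ we identify this variety with the moduli space of $n$ centered instantons, as the Higgs branch conjecture predicts.
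\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct simple vertex algebras $\V_n(\g)$, where $n$ is a positive integer and $\g$ belongs to the Deligne series
$$0,\ A_1,\ A_2,\ G_2,\ D_4,\ F_4,\ E_6,\ E_7,\ E_8,$$
and we study their generators and associated varieties. Throughout, $\nu=1+h^\vee/6$ if $\g\neq0$, and $\nu=6/5$ if $\g=0$.

Four-dimensional $N=2$ superconformal theories give rise to vertex algebras \cite{B+}. The Higgs branch conjecture \cite{BR} says that the associated variety of such an algebra is the Higgs branch of the theory. A basic family of examples is formed by the rank $n$ instanton theories of types $H_0,H_1,H_2,D_4,E_6,E_7,E_8$, where the first three correspond to $\g=0,A_1,A_2$. Their Higgs branches are the moduli spaces of $n$ centered instantons. Their vertex algebras should contain commuting affine subalgebras for $\g$ and $sl_2$, with central charge and levels
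\begin{equation}\label{data}
\begin{gathered}
c=-3\nu n^2-9(\nu-1)n+1,\\
k_{\g}=-n\nu,\qquad k_{sl_2}=-\tfrac12(n-1)(n\nu+1)
\end{gathered}
\end{equation}
(cf. \cite{AT}, \cite{BMPR}).

For $n=1$ these are the Lee--Yang model and the simple affine vertex algebras of level $-\nu$, whose associated varieties are known \cite{AM}. For $n=2$, C. Beem, C. Meneghelli, W. Peelaers and L. Rastelli \cite{BMPR} found a uniform construction, which also works for $G_2$ and $F_4$, and raised the problem of extending it to all $n$. In higher rank one has candidates defined by BRST cohomology: for $D_4$ from gauge theory \cite{B+}, and for $E_6,E_7,E_8$ from class $\mathcal S$ \cite{Ar2}. As far as we know, no construction for $n\ge3$ was available in the five remaining cases.

We shall solve this problem with an idea of D. Adamovi\'c \cite{A1}. He realized $\widehat{sl_2}$ in a free field algebra so that the current $e$ is a coordinate, which can be inverted and raised to fractional powers. He then showed that the maximal $sl_2$--integrable submodule is a simple vertex superalgebra, namely the $N=4$ algebra with $c=-9$. This idea was developed in \cite{A2}, \cite{BoMR}, \cite{BMR}, \cite{BMPR} and \cite{AKM}.

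Our starting point is the tensor product of $n$ copies of the rank one algebra with $n$ copies of the $\beta\gamma$ system, in which the differences of coordinates are inverted. We find an explicit action of $\widehat{sl_2}$ on it. The current $f$ is a chiral analogue of the spin Calogero--Moser Hamiltonian of Gibbons and Hermsen \cite{GH}; see (\ref{def-f}). The maximal $sl_2$--integrable submodule of the $S_n$--invariants is the tensor product of one $\beta\gamma$ system with the vertex algebra $\V_n(\g)$. For all $n\ge1$ and all nine $\g$ we prove the following.
\begin{enumerate}
\item $\V_n(\g)$ is simple and has the central charge and levels (\ref{data}) (Theorem \ref{simple} and Corollary \ref{centered}).
\item It is strongly generated by three explicit finite series of multiplets (Theorem \ref{generators}).
\item It is quasi-lisse. Its associated variety is irreducible, of dimension $2nh^\vee-2$ if $\g\ne0$ and $2n-2$ if $\g=0$ (Theorem \ref{variety}).
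\end{enumerate}
For $H_0$, $H_1$ and $H_2$ we also prove that the associated variety is the moduli space of $n$ centered instantons (Theorem \ref{higgs}).

For the other six Lie algebras we describe the associated variety explicitly, but we do not prove that it is the Uhlenbeck space. Nor do we compare $\V_n(\g)$ with the BRST candidates. The relation with the physical theories, which have no mathematical definition, is through the invariants just listed.

Let us mention further related work. Vertex superalgebras attached to Hilbert schemes, quiver varieties and other Hamiltonian reductions are studied in \cite{AKM}, \cite{CSYZ} and \cite{ADS}. Our algebras are purely even, and their construction uses no reduction. We reduce calculations in rank $n$ to rank two by working along each diagonal separately. This is modeled on the factorization of Uhlenbeck spaces \cite{BFG} and on the codimension one arguments for Coulomb branches \cite{BFN}.

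\section{Preliminaries}

In this section we fix notation, recall the rank one algebras, and introduce the free fields.

For a vertex algebra $A$ we write $a(z)=\sum a_{(j)}z^{-j-1}$ and $[a_\la b]=\sum_{j\ge0}\frac{\la^j}{j!}a_{(j)}b$ (cf. \cite{K}). The translation operator is denoted by $\pa$ or by a prime. Let $C_2(A)$ be the span of all $a_{(-2)}b$. Then $R_A=A/C_2(A)$ is a Poisson algebra, and the associated variety $X_A$ is its reduced spectrum \cite{Ar1}. A strongly finitely generated vertex algebra is quasi-lisse if $X_A$ has finitely many symplectic leaves \cite{AK}.

We shall use Li's decreasing filtration $F^jA$ \cite{Li2}. It satisfies $F^0A=A$, $F^1A=C_2(A)$ and $a_{(i)}F^jA\subset F^{j-i-1}A$. Its associated graded algebra is a commutative differential algebra generated by $R_A$, and is graded by the number of derivatives.

\subsection*{The rank one algebras}
If $\g\ne0$, let $U$ be the simple affine vertex algebra of $\g$ at level $-\nu$. If $\g=0$, let $U$ be the simple Virasoro vertex algebra with $c=-22/5$. The conformal vector $\omega_U$ has central charge $c_U=10-12\nu$. We normalize the invariant form of $\g$ by $(\theta,\theta)=2$. Sums over $b$ or $c$ run over an orthonormal basis of $\g$. In all nine cases
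\begin{equation}\label{deligne}
\nu\dim\g=2(6\nu-5)(5\nu-6),\qquad \sum_b b_{(-1)}b=2(5\nu-6)\omega_U.
\end{equation}
We need the following known facts.
\begin{enumerate}
\item[(U1)] If $\g=0$, then $(\omega_U)_{(-1)}\omega_U=\frac3{10}\pa^2\omega_U$, and $X_U$ is a point.
\item[(U2)] If $\g\ne0$, the symmetrization map $S^2\g\to U$ vanishes on all irreducible components except the trivial one and the one of highest weight $2\theta$. The variety $X_U$ is the closure of the minimal nilpotent orbit (see \cite{AM}, and \cite{P} for $A_2$).
\end{enumerate}

\subsection*{Free fields}
Put $x_{ij}=x_i-x_j$ and $\OO_n=\C[x_1,\dots,x_n][x_{ij}^{-1}]$. Consider the vertex algebra
$$\F_n=U^{\otimes n}\otimes\OO_n[x_i',x_i'',\dots,y_i,y_i',\dots],\qquad y_i(z)x_j(w)\sim\frac{\delta_{ij}}{z-w}.$$
The second factor is the localized $\beta\gamma$ system (cf. \cite{MSV}). Juxtaposition always means the product in the polynomial ring, so operator products are given by Wick's theorem. For $a\in U$, let $a_i$ be its copy in the $i$-th factor, and let $\omega_i$ be the copy of $\omega_U$. The group $S_n$ acts by permuting the indices. A vector is called \emph{scalar} if it involves neither $U^{\otimes n}$ nor the $y_i^{(j)}$.

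We give $x_i$ and $y_i$ weight $\frac12$, and charge $1$ and $-1$ respectively. All subalgebras below are graded by weight and charge. The \emph{degree} is the weight minus half the charge. It is a nonnegative integer, and the subspace of degree zero is $\OO_n$. Define
\begin{equation}\label{eh}
\begin{gathered}
e=\frac12\sum_i x_i^2,\qquad h=\sum_i x_iy_i-\nu\sum_{i<j}\frac{x_{ij}'}{x_{ij}},\\
\omega=\frac12h'-\sum_i(x_iy_i'-\omega_i).
\end{gathered}
\end{equation}
Wick's theorem gives
$$[e_\la e]=0,\qquad [h_\la e]=2e,\qquad [h_\la h]=2\kappa\la,\qquad\kappa=-\frac n2-\nu\binom n2.$$
The vector $\omega$ is the standard conformal vector modified by the derivative of the self-commuting current $-\frac\nu2\sum x'_{ij}/x_{ij}$. It is a conformal vector of central charge
$$n(c_U-1)-6\nu\binom n2=-3\nu n^2-9(\nu-1)n,$$
and $e,h$ are primary. The operators $L(0)$ and $h_{(0)}$ measure weight and charge.

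The \emph{order} of a vector is its degree as a polynomial in the $y_i^{(j)}$. Its \emph{symbol} is its component of highest order. For a subalgebra $A$, let $\gr A$ be the span of the symbols of its elements. Put
$$B=U\otimes\C[x,x',\dots,y,y',\dots].$$
A symbol is \emph{polynomial} if it lies in $B^{\otimes n}$. Every contraction lowers the order, so the leading term of a product is computed without contractions between $x$ and $y$.

\begin{lemma}\label{symbol}
Let $f\in\F_n$ be the sum of $-\frac12\sum y_i^2$, of terms of order one not involving $U^{\otimes n}$, and of terms of order zero. If $f_{(0)}^Na=0$ for some $N$, then the symbol of $a$ is polynomial.
\end{lemma}
\begin{proof}
The operator $f_{(0)}$ raises the order by at most one, and its leading part is the derivation $-\sum y_i^{(j)}\pa/\pa x_i^{(j)}$. So a power of this derivation kills the symbol. But the derivation turns a pole of order $m>0$ along $x_i=x_j$ into a pole of order $m+1$.
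\end{proof}

\subsection*{Localization}
Let $\pi$ be a partition of $\{1,\dots,n\}$ into blocks, and $S_\pi$ the subgroup preserving each block. Let $\delta_\pi$ be the product of the $x_{ij}^2$ over the pairs $i<j$ in different blocks. Set
$$P_\pi=\C[x_1,\dots,x_n]^{S_\pi},\qquad Z_\pi=P_\pi[\delta_\pi^{-1}].$$
We write $P_n$ for the ring of symmetric polynomials and $\delta=\prod_{i<j}x_{ij}^2$. The ring $\OO_n$ is \'etale over $P_\pi$, and $Z_\pi$ is \'etale over $P_n$.

Consider formal power series over $\OO_n$ in the commuting modes $(x_i)_{(j)}$, $j\ne-1$. Series which are homogeneous for the degree act on $\F_n$, and the modes of any $\phi\in\OO_n$ are such series. Let $\beta_1,\dots,\beta_n$ be homogeneous free generators of $P=P_\pi$. By the lifting property of \'etale maps, $\beta_k\mapsto(\beta_k)_{(-1)}$ extends uniquely to a homomorphism $\phi\mapsto\phi\,*$ from $\OO_n$ to series of degree zero, such that $\phi\,*$ has constant term $\phi$.

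In this way $\F_n$ becomes an $S_\pi$--equivariant $\OO_n$--module. Both $\phi\,*$ and $\phi_{(-1)}$ multiply symbols by $\phi$. In particular this module is torsion-free.

\begin{lemma}\label{loc}
Let $A\subset\F_n$ be a subalgebra containing $P=P_\pi$, and let $Z\subset\OO_n$ be a ring \'etale over $P$.
\begin{enumerate}
\item $Z*A$ is the subalgebra generated by $Z$ and $A$. If $I$ is an ideal of $A$, then $Z*I$ is an ideal of $Z*A$.
\item If $A\subset\F_n^{S_\pi}$, then $R_{Z*A}=Z\otimes_PR_A$.
\item Let $g\in P$ be invertible in $\OO_n$. The subalgebra $A[g^{-1}]$ generated by $A$ and $g^{-1}$ consists of all $a$ such that $g_{(-1)}^Na\in A$ for large $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi_\alpha\in Z$ be the Taylor coefficients of $\phi\in Z$ in the coordinates $\beta$. For an operator $Q$, let $Q^{[\alpha]}$ be the iterated commutator $[\dots[Q,(\beta_k)_{(-1)}],\dots]$ in which $\beta_k$ occurs $\alpha_k$ times. Then
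\begin{align}
\phi(z)&=\sum_\alpha\phi_\alpha*(\beta(z)-\beta_{(-1)})^\alpha,\label{T1}\\
a_{(m)}(\phi*w)&=\sum_\alpha\phi_\alpha*\bigl(a_{(m)}^{[\alpha]}w\bigr).\label{T2}
\end{align}
Both formulas are clear for $\phi\in P$, and they extend to $Z$ by uniqueness of lifting. For (\ref{T2}) we apply uniqueness to left and right multiplication by the operators $\phi\,*$ on the bimodule generated by $a_{(m)}$. These two actions agree modulo nilpotents, since a commutator with a mode of a function lowers the order of $a$.

If $a\in A$ and $\alpha\neq0$, then $a_{(m)}^{[\alpha]}$ is a sum of modes of index less than $m$ of elements of $A$. So $Z*A$ and $Z*I$ are stable under the modes of $Z$ and $A$. This proves (1).

Put $C=Z*C_2(A)$. By (\ref{T1}) and (\ref{T2}), the modes of index at most $-2$ of $Z$ and $A$ map $Z*A$ into $C$, and the modes of index $-1$ preserve $C$. By (\ref{T1}) and induction on the order, $Z*A$ is spanned by the vectors $\phi_{(-1)}a$. The formula for the modes of a normally ordered product now gives $C_2(Z*A)\subset C$. The opposite inclusion follows from (\ref{T1}).

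If $A\subset\F_n^{S_\pi}$, the map $Z\otimes_PA\to Z*A$ is injective after inverting $\delta$, by Galois descent. Its source is torsion-free, so it is an isomorphism. This proves (2).

The operators $g\,*$ and $g_{(-1)}$ commute, preserve $A$, and differ by an operator which is nilpotent in each degree. Hence (3) follows from (1).
\end{proof}

\section{Realization of $\widehat{sl_2}$ in rank two}

In this section $n=2$. Up to a change of variables, the realization below is that of \cite{BMPR}, and the formula for $\sff$ is a special case of the one in \cite{A2}. We include proofs, since everything else depends on these formulas.

Write $x_{1,2}=X\pm u$ and $y_{1,2}=\frac12(Y\pm v)$. Then $\F_2=M\otimes\mathcal G$, where $M$ is the $\beta\gamma$ system generated by $X,Y$, and $\mathcal G$ is generated by $U\otimes U$, $u^{\pm1}$ and $v$. We have $v(z)u(w)\sim(z-w)^{-1}$. Set
$$\Sigma=\Sigma_{12}=\frac\nu2(\omega_1+\omega_2)+\frac12\sum_bb_1b_2 .$$
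Let $\mathcal K=\{a_1-a_2\mid a\in\g\}$ if $\g\neq0$, and $\mathcal K=\C(\omega_1-\omega_2)$ if $\g=0$.

\begin{lemma}\label{sigma}
The vector $\Sigma$ commutes with the currents $a_1+a_2$, $a\in\g$, and
\begin{equation}\label{SS}
[\Sigma_\la\Sigma]=(3-2\nu)(\pa+2\la)\Sigma+\frac{\la^3}6\nu(2\nu-3)(6\nu-5).
\end{equation}
For $K\in\mathcal K$ we have
$$\Sigma_{(1)}K=\nu K,\qquad\Sigma_{(j)}K=0\quad(j\ge2),\qquad\Sigma_{(0)}^2K=2\Sigma_{(-1)}K.$$
\end{lemma}
\begin{proof}
For $\g=0$ this follows directly from (U1). Let $\g\neq0$. By (\ref{deligne}),
$$\Sigma=(3-2\nu)(\omega_1+\omega_2)+\frac14\sum_b(b_1+b_2)_{(-1)}(b_1+b_2).$$
If $\nu\ne\frac32$, this is $3-2\nu$ times the coset conformal vector for the diagonal currents. If $\nu=\frac32$, it is their Segal--Sugawara vector at the critical level. Together with $\Sigma_{(3)}\Sigma=\frac{\nu^2}4(c_U+\dim\g)$, this gives the first assertion.

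For $K=a_1-a_2$ one finds $\Sigma_{(j)}K=\delta_{j,1}\nu K$ for $j\geq1$, and
$$\Sigma_{(0)}K=\nu\pa K+\sum_b[b,a]_1b_2.$$
The vector $\chi=(\Sigma_{(0)}^2-2\Sigma_{(-1)})K$ has weight $3$ and is antisymmetric in the two factors. Its component of weights $(2,1)$, paired with $d\in\g$ in the second factor, is
$$\Bigl(\frac{3\nu}2-1\Bigr)\pa[d,a]+\frac12\sum_cc_{(-1)}[[d,c],a]-d_{(-1)}a+\nu(a,d)\omega_U .$$
We symmetrize the products and use $\sum_c[c,[[d,c],a]]=-h^\vee[d,a]$. The coefficient of $\pa[d,a]$ becomes $\frac{3\nu}2-1-\frac{h^\vee}4-\frac12=0$. What remains is the symmetrization of the quadratic function
$$\xi\mapsto\frac12([d,\xi],[a,\xi])-(d,\xi)(a,\xi)+\frac{\nu\,(a,d)(\xi,\xi)}{2(5\nu-6)} .$$
This function vanishes on the minimal nilpotent orbit, where $[\xi,[\xi,a]]=-2(\xi,a)\xi$. So it has no component of highest weight $2\theta$. Its trace is $(-h^\vee-1+6\nu-5)(a,d)=0$, so it has no trivial component. By (U2) its image in $U$ is zero.

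Thus $\chi=w_1-w_2$ with $w\in U$ of weight $3$. The positive modes of the diagonal currents kill $K$, hence $\chi$, hence $w$. Since $U$ is simple, $w=0$.
\end{proof}

Put $\mu=\nu(\nu-1)$, and define
\begin{gather*}
\se=u^2,\qquad\sh=uv-\nu\frac{u'}u,\qquad\eta=uv'-\omega_1-\omega_2,\\
\sff=\frac12F,\qquad F=-\frac12v^2+\nu\frac{v'}u+\mu\Bigl(\frac{u''}{u^3}-\frac32\frac{u'^2}{u^4}\Bigr)+\frac\Sigma{u^2}.
\end{gather*}
The vectors $\se$, $\sh$ and $\frac12\sh'-\eta$ are the parts of $e$, $h$ and $\omega$ which lie in $\mathcal G$.

\begin{lemma}\label{reduction}
Assume that $w\in\mathcal G$ has charge $m$ and is killed by $\se_{(j)}$ for $j\ge0$ and by $\sh_{(j)}$ for $j\ge1$. Then $w\in u^m(U\otimes U)$.
\end{lemma}
\begin{proof}
If $v^{(j)}$ is the highest derivative of $v$ in the symbol $s$ of $w$, then $\se_{(j)}w$ has symbol $-2u\,\pa s/\pa v^{(j)}\neq0$. So $w$ has order zero. If $u^{(j)}$, $j\ge1$, is the highest derivative of $u$ in $w$, then $\sh_{(j)}w=j!\,u\,\pa w/\pa u^{(j)}\neq0$.
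\end{proof}

Here and in the next proof it is convenient to note that $\se_{(j)}$ and $\sh_{(j)}$ carry the same normalizing factor $j!$ on the $j$-th derivatives; only the nonvanishing of these expressions is used.

\begin{proposition}\label{ranktwo}
The vectors $\se,\sh,\sff$ are primary and satisfy the relations of $\widehat{sl_2}$ at level $-\nu-\frac12$. Moreover $\sff_{(0)}^2(uK)=0$ for $K\in\mathcal K$.
\end{proposition}
\begin{proof}
Wick's theorem gives $[\se_\la\sff]=\sh-(\nu+\frac12)\la$ and
$$[(uv)_\la F]=-2F-\nu\la Q,\qquad[(u'/u)_\la F]=-\la Q,$$
where $Q=v/u+(\nu-1)u'/u^3-\la(\nu-\frac12)/u^2$. Hence $[\sh_\la\sff]=-2\sff$.

Suppose that $F_{(j)}F\ne0$ with $j\ge0$ maximal. By skew-symmetry $j$ is odd. By the Jacobi identity, Lemma \ref{reduction} applies to this vector. So it equals $u^{-4}a$ with $a\in U\otimes U$ of weight $3-j$, and $j=1$ or $3$. Collecting the terms of this form, we get
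\begin{align*}
j=3:\quad a&=15\mu-12\nu\mu+\nu^2+\nu(2\nu-3)(6\nu-5)=0,\\
j=1:\quad a&=\bigl(-6+4\nu+2(3-2\nu)\bigr)\Sigma=0.
\end{align*}
If the four summands of $F$ are numbered from left to right, the terms for $j=3$ come from the pairs $(1,3)$, $(2,3)$, $(2,2)$, $(4,4)$. Those for $j=1$ come from $(1,4)$, $(2,4)$, $(4,4)$. Therefore $[F_\la F]=0$.

Since $\se$ and $\sh$ are primary, Lemma \ref{reduction} also applies to $L(m)F$, $m\ge1$. So $L(m)F=u^{-2}a$, where $a$ is $\g$--invariant of weight $2-m$. Only $m=2$ is possible, and then $a=6\mu+\nu+\frac\nu2c_U=0$.

Finally, $F_{(1)}(uK)=u^{-1}(\Sigma_{(1)}-\nu)K=0$. So $uK$ is a highest weight vector of charge one for $\widehat{sl_2}$, and $F_{(0)}^2(uK)$ is a singular vector. By Lemma \ref{reduction} it has the form $u^{-3}a$. We have
$$F_{(0)}(uK)=-vK+u^{-1}\Sigma_{(0)}K-\nu u'u^{-2}K.$$
Applying $F_{(0)}$ again gives $a=-2\Sigma_{(-1)}K+\Sigma_{(0)}^2K$, which is zero by Lemma \ref{sigma}.
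\end{proof}

Let $W$ be the maximal $sl_2$--integrable submodule of $\mathcal G^{S_2}$. It is a subalgebra, and its symbols are polynomial by Lemma \ref{symbol}. We have
\begin{equation}\label{inW}
\se,\ \sh,\ \sff,\ \eta,\ a_1+a_2,\ u(a_1-a_2),\ u(\omega_1-\omega_2)\in W\qquad(a\in\g).
\end{equation}
For $\g\neq0$ the last vector is a multiple of $\sum_b(b_1+b_2)_{(-1)}u(b_1-b_2)$.

\begin{remark}
Relation (\ref{SS}) also holds with $\nu=1$ when $\Sigma$ is the conformal vector of a pair of symplectic fermions. The level is then $-\frac32$. This is the situation of \cite{A1}, written in the coordinate $u=\se^{1/2}$.
\end{remark}

\section{A chiral Calogero--Moser Hamiltonian and the vertex algebra $V_n$}

In this section we shall extend the action of $\widehat{sl_2}$ to every $n$. Define
\begin{equation}\label{def-f}
\begin{gathered}
f=-\frac12\sum_iy_i^2+\sum_{i<j}\Phi_{ij},\\
\Phi_{ij}=\frac{2\Sigma_{ij}}{x_{ij}^2}+\nu\frac{y_i'-y_j'}{x_{ij}}+\mu\Bigl(3\frac{(x_{ij}')^2}{x_{ij}^4}-\pa^2\frac1{x_{ij}^2}\Bigr).
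\end{gathered}
\end{equation}
For $n=2$ we have $f=\sff-\frac14Y^2$. We shall obtain the relation $[f_\la f]=0$ by placing $f$ in a subalgebra which has no vectors of the relevant weight and charge.

Let $V_1=\F_1$ and $V_2=M\otimes W$. For $n\ge2$, let $\pi$ be the partition whose only block with more than one element is $\{1,2\}$, and put
$$\A_{12}=(V_2\otimes V_1^{\otimes(n-2)})[\delta_\pi^{-1}].$$
The subalgebras $\A_{ij}$ are obtained by permuting the indices. Define
$$V_n=\F_n^{S_n}\cap\bigcap_{i<j}\A_{ij}=\F_n^{S_n}\cap\A_{12}.$$
By Lemma \ref{loc}(3), the symbols of $\A_{ij}$ have no pole along $x_i=x_j$. Hence
\begin{equation}\label{grV}
\gr V_n\subset(B^{\otimes n})^{S_n}.
\end{equation}

For a function $g(x)$, let
$$\Xi_i[g]=g(x_i)y_i'-g_x(x_i)\omega_i-\frac{\nu-1}2g_{xxx}(x_i)(x_i')^2 .$$

\begin{lemma}\label{key}
Let $g(x)$ be a polynomial, or a power of $(x-x_l)^{-1}$ with $l\ge3$. Then $\A_{12}$ contains
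$$\sum_{i=1}^2g(x_i),\qquad\sum_{i=1}^2g(x_i)x_i',\qquad\sum_{i=1}^2g(x_i)a_i\quad(a\in\g),\qquad\sum_{i=1}^2\Xi_i[g].$$
\end{lemma}
\begin{proof}
Let $Z=Z_\pi\subset\A_{12}$, and write $g(X\pm u)=H\pm uG$ with $H,G\in Z$. The first three sums are $2H$, $2HX'+G(u^2)'$ and $H(a_1+a_2)+G\,u(a_1-a_2)$. They lie in $\A_{12}$ by (\ref{inW}).

For the last sum we calculate modulo $\A_{12}$. For $\phi\in Z$ we have $\phi\,u^2u'^2\equiv0$ and $\phi\,uu''\equiv-\phi\,u'^2$. Put $G_2=u^{-1}\pa_uG\in Z$. By Wick's theorem, $\eta_{(-1)}G=G\eta-\frac12G_2uu''$. Therefore
\begin{equation}\label{k1}
G\eta\equiv-\tfrac12G_2u'^2 .
\end{equation}
The same calculation with $u^2$ in place of $G$ gives $u^2(\omega_1+\omega_2)\equiv u^3v'+u'^2$. Next,
$$\sh_{(-2)}u^2-\sh_{(-1)}(uu')=u^3v'+(\tfrac12-\nu)uu''+(2\nu-1)u'^2,$$
so $u^3v'\equiv(\frac32-3\nu)u'^2$. It follows that
\begin{equation}\label{k2}
u^2(\omega_1+\omega_2)\equiv(\tfrac52-3\nu)u'^2.
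\end{equation}
Both sides have order zero, so (\ref{k2}) may be multiplied by any element of $Z$.

Now $g_x(X\pm u)=G+u^2G_2\pm\pa_uH$, and $\pa_uH\,(\omega_1-\omega_2)\equiv0$ by (\ref{inW}). Hence
\begin{align*}
\sum_{i=1}^2\bigl(g(x_i)y_i'-g_x(x_i)\omega_i\bigr)&\equiv HY'+G\eta-G_2u^2(\omega_1+\omega_2)\\
&\equiv3(\nu-1)G_2u'^2 .
\end{align*}
On the other hand, $g_{xxx}(x_1)+g_{xxx}(x_2)-6G_2\in u^2Z$. This gives $\sum_{i=1}^2g_{xxx}(x_i)(x_i')^2\equiv6G_2u'^2$, and the lemma follows.
\end{proof}

For $m\ge0$ and $a\in\g$ define
\begin{equation}\label{traces}
p_m=\sum_ix_i^m,\qquad J_m(a)=\sum_ix_i^ma_i,\qquad\Theta_m=\sum_i\Xi_i[x^{m+1}].
\end{equation}

\begin{theorem}\label{sl2}
The vertex algebra $V_n$ contains $e,h,f,\omega$ and the vectors (\ref{traces}). It is $\frac12\Z_{\ge0}$--graded, its weight spaces are finite-dimensional, and the one of weight zero is $\C\mathbf 1$. The vectors $e,h,f$ and $J_0(a)$ define commuting actions of $\widehat{sl_2}$ at level $\kappa$ and of $\widehat\g$ at level $-n\nu$.
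\end{theorem}
\begin{proof}
The vectors (\ref{traces}) lie in $V_n$ by Lemma \ref{key}. To see that $f\in\A_{12}$, it is enough to consider $\Phi_{1l}+\Phi_{2l}$ for $l\ge3$. With $g=(x-x_l)^{-1}$,
$$\Phi_{il}=\nu\,\Xi_i[g]+\frac{\nu\omega_l+\sum_bb_ib_l}{x_{il}^2}-\frac{\nu y_l'}{x_{il}}+3\mu\frac{(x_l')^2-2x_i'x_l'}{x_{il}^4}-\mu\,\pa^2\frac1{x_{il}^2}.$$
After summation over $i=1,2$, each term lies in $\A_{12}$ by Lemma \ref{key}. So $f\in V_n$.

Wick's theorem gives $[e_\la f]=h+\kappa\la$. Hence $h\in V_n$ and $\omega=\frac12h'-\Theta_0\in V_n$.

The assertion on weight spaces follows from (\ref{grV}). That inclusion also shows that the charge of a nonzero vector of weight $\Delta$ is at most $2\Delta$ in absolute value. Therefore $f_{(j)}f=0$ for $j\ge0$, and $h_{(j)}f=L(j)f=0$ for $j\ge1$. Finally, $J_0(a)$ commutes with each $\Sigma_{ij}$, and hence with $f$.
\end{proof}

\section{Simplicity of $V_n$}

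Let $(\F_n^{S_n})^{int}$ be the maximal $sl_2$--integrable submodule of $\F_n^{S_n}$. It is a subalgebra containing $V_n$, and by Lemma \ref{symbol} it also satisfies (\ref{grV}).

\begin{theorem}\label{simple}
The vertex algebra $V_n$ is simple, and
$$V_n=(\F_n^{S_n})^{int},\qquad V_n[\delta^{-1}]=\F_n^{S_n}.$$
It is generated by $f$ and the vectors (\ref{traces}).
\end{theorem}
\begin{proof}
Let $A\subset V_n$ be generated by these vectors. Modulo scalar vectors, $f_{(0)}p_m=-m\sum x_i^{m-1}y_i$. By inverting the Vandermonde matrix we see that the subalgebra $\OO_n*A$ contains all $y_i$ and $a_i$, and then all $\omega_i$. So $\OO_n*A=\F_n$. Averaging over $S_n$ gives $A[\delta^{-1}]=\F_n^{S_n}$.

Let $I\ne0$ be an ideal of $A$. Since $\F_n$ is simple, Lemma \ref{loc} gives $\OO_n*I=\F_n$. So $I$ contains a nonzero homogeneous polynomial $\psi\in P_n$, say of degree $d$. The operator $-2f_{(1)}$ acts on $P_n$ as
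$$\mathcal L=\sum_i\frac{\pa^2}{\pa x_i^2}+2\nu\sum_{i<j}\frac1{x_{ij}}\Bigl(\frac\pa{\pa x_i}-\frac\pa{\pa x_j}\Bigr).$$
We use the Gaussian measure familiar from the theory of Dunkl operators, $d\rho=e^{-|x|^2/2}\delta^\nu dx$ on $\mathbb R^n$. For homogeneous $\phi$, integration by parts gives $\int\mathcal L\phi\,d\rho=\deg\phi\int\phi\,d\rho$. Since $\int\psi\bar\psi\,d\rho>0$, the constant $\mathcal L^d(\psi\bar\psi)\in I$ is nonzero. Thus $A$ is simple.

It remains to prove that $A$ equals $N=(\F_n^{S_n})^{int}$. Let $A^0\subset N^0$ be the subalgebras of integer weight. Then $A^0$ is simple \cite{DM}. By (\ref{grV}), the weight one subspace of $N$ has no $sl_2\oplus\g$--invariants, so $L(1)$ kills it. Hence $N^0$ has an invariant bilinear form with $(\mathbf 1,\mathbf 1)=1$ \cite{Li1}.

This form is nondegenerate on $A^0$, so $N^0=A^0\oplus(A^0)^\perp$ as $A^0$--modules. If $a\in(A^0)^\perp$, then $\delta_{(-1)}^ka$ lies in both summands for large $k$. So $a=0$, and $N^0=A^0$.

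The vectors $p_1$ and $q_1=-f_{(0)}p_1=\sum y_i$ lie in $A$. For $a\in N$ of half-integer weight, $na=[(q_1)_{(0)},(p_1)_{(-1)}]a\in A$.
\end{proof}

The vectors $p_1,q_1$ generate a $\beta\gamma$ system $M$. As usual it splits off as a tensor factor, and we define $\V_n(\g)$ by
$$V_n=M\otimes\V_n(\g).$$
Let $\bar e,\bar h,\bar f$ be the parts of $e,h,f$ in $\V_n(\g)$. The factor $M$ contributes $-1$ to the central charge and $-\frac12$ to the level of $sl_2$. So we have:

\begin{corollary}\label{centered}
$\V_n(\g)$ is a simple conformal vertex algebra with central charge and levels (\ref{data}).
\end{corollary}

\section{Strong generators of $V_n$}

We shall first determine which sums $\phi_1+\phi_2$ can be symbols in rank two. Let $\mathcal P\subset B$ be the $\C[\pa]$--span of
$$g,\qquad g\,a,\qquad g\,x',\qquad g\,y'\qquad(g\in\C[x,y],\ a\in\g).$$

\begin{lemma}\label{primitive}
If $\phi\in B$ and $\phi_1+\phi_2\in\gr V_2$, then $\phi\in\mathcal P$.
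\end{lemma}
\begin{proof}
We have $\gr V_2=\gr M\otimes\gr W$. The space $\gr W$ is graded by the number of factors $u^{(j)},v^{(j)}$, and it is stable under the leading parts of $\se_{(0)}$, $\sff_{(0)}$ and $\sh_{(1)}$. We expand $\phi_1+\phi_2$ in these variables and examine the first three terms.

\emph{The constant term.} Let $a\in U$ be homogeneous with $a_1+a_2\in W$. This vector is $sl_2$--invariant, and $F_{(0)}(a_1+a_2)=0$ forces $\Sigma_{(0)}(a_1+a_2)=0$. The component of this equation in $U\otimes\mathbf 1$ gives $\pa a\in\C[\pa]\g$. So $a\in\C\mathbf 1+\C[\pa]\g$. Using the action of $\g$, we may therefore assume that the $U$--part of $\phi$ lies either in $\C[\pa]\g$ or in $\C\mathbf 1$.

We may also assume that $\phi$ has exactly $m$ factors $x^{(j)},y^{(j)}$. We encode $\phi$ by an $S_m$--equivariant polynomial $Q(\la_1,\dots,\la_m)$ with values in $(\C^2)^{\otimes m}$, where $\la_i$ records derivatives of the $i$-th factor. In the first case $Q$ also takes values in $\g$, and has one more variable $\la_0$ for derivatives of the current.

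\emph{The linear term.} Let $N$ be the space of polynomials $\sum c_{ij}\la_0^i\la_1^j$ such that $\sum c_{ij}u^{(j)}\pa^iK\in W$ for $K\in\mathcal K$, where $\g\ne0$. It contains $\C[\la_0+\la_1]$. It is stable under both partial derivatives, because $(b_1+b_2)_{(1)}$ and $\sh_{(1)}$ act by them. If $N$ were larger than $\C[\la_0+\la_1]$, it would contain $\la_1$. But $F_{(2)}(u'K)=-2\nu K/u$ is not polynomial.

So in the first case $(\pa_{\la_0}-\pa_{\la_i})Q=0$ for all $i$. Then $Q$ depends only on $\la_0+\dots+\la_m$, and $\phi\in\mathcal P$.

\emph{The quadratic term.} Let $w=\sum c_{ij}u^{(i)}u^{(j)}\in W$. After subtracting an element of $\C[\pa]u^2$, we may assume that $i,j\ge1$. If $w\neq0$ and $u^{(r)}$ is the highest derivative in $w$, then
$$F_{(r+1)}w=-\nu\,(r+1)!\,u^{-1}\pa w/\pa u^{(r)}+\text{const}$$
is not polynomial. So $w=0$.

Thus the triplet component of a quadratic element of $\gr W$ depends only on $\la_1+\la_2$. The operator $\sh_{(1)}$ sends a singlet $q(\la_1,\la_2)$ to the triplet $(\pa_{\la_1}-\pa_{\la_2})q$. Hence $(\pa_{\la_1}-\pa_{\la_2})^2$ kills both components.

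So in the second case $(\pa_{\la_i}-\pa_{\la_j})^2Q=0$ for all $i,j$. These operators span all products of two differences of partial derivatives. It follows that $Q=Q_0(s)+\sum\la_iQ_i(s)$ with $s=\sum\la_i$, and so $\phi\in\mathcal P$.
\end{proof}

\begin{proposition}\label{strong}
$V_n$ is strongly generated by the images of the vectors (\ref{traces}) under the powers of $f_{(0)}$.
\end{proposition}
\begin{proof}
We treat all $n$ at once. Consider finite sequences $a=(a^k)_{k\ge0}$ with $a^k\in\F_k^{S_k}$. For a finite set $I$ of indices, let $a_I$ be the copy of $a^{|I|}$ in the variables labeled by $I$, and put $a[I]=\sum_{I'\subset I}a_{I'}$. Call $a$ \emph{admissible} if $a[\{1,\dots,n\}]\in V_n$ for all $n$.

Admissible sequences are closed under all products, and they include $f$ and (\ref{traces}). By Theorem \ref{simple}, every element of $V_n$ comes from an admissible sequence.

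Call the images of (\ref{traces}) under the operators $\pa^if_{(0)}^j$ \emph{basic}. The space $\mathcal P$ is generated from $x^m$, $x^ma$ and $x^{m+1}y'$ by $\pa$ and the leading part of $f_{(0)}$. So for each $\phi\in\mathcal P$ of fixed order, some combination of basic sequences has symbol $\sum_i\phi_i$. We claim that every admissible $a$ is a normally ordered polynomial in basic sequences.

Let $d$ be the highest order which occurs in $a$. Let $k$ be maximal such that the order $d$ part $s$ of $a^k$ is nonzero. If $k=0$, then $a$ is a constant. Let $k\ge1$. By (\ref{grV}) and inclusion--exclusion, $s\in(B^{\otimes k})^{S_k}$. With $K=\{3,\dots,k+1\}$, the vector
$$\sum_{I\subset K}(-1)^{|K\setminus I|}a[\{1,2\}\cup I]=a_K+a_{\{1\}\cup K}+a_{\{2\}\cup K}+a_{\{1,2\}\cup K}$$
lies in $\A_{12}\subset\F_{k+1}$. Its order $d$ part is $t=t_0+s_{\{1\}\cup K}+s_{\{2\}\cup K}$, where $t_0\in\mathbf 1\otimes B^{\otimes(k-1)}$. Hence $\delta_\pi^Nt\in\gr V_2\otimes B^{\otimes(k-1)}$ for some $N$.

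View $\delta_\pi$ as a polynomial in $x_3,\dots,x_{k+1}$ over $P_2$. Its lexicographically leading coefficient is $1$, so it can be canceled. By Lemma \ref{primitive}, $s\in\mathcal P\otimes B^{\otimes(k-1)}$. By symmetry, $s\in S^k\mathcal P$.

We can therefore subtract from $a$ a combination of normally ordered products of $k$ basic sequences so that $(d,k)$ decreases lexicographically. The claim follows by induction.
\end{proof}

\begin{theorem}\label{generators}
$\V_n(\g)$ is strongly generated by the following modules over $sl_2\oplus\g$:
$$\begin{array}{lll}
S^m\C^2\otimes\C&\text{of weight }m/2,&2\le m\le n,\\
S^m\C^2\otimes\g&\text{of weight }m/2+1,&0\le m\le n-1,\\
S^m\C^2\otimes\C&\text{of weight }m/2+2,&0\le m\le n-2.
\end{array}$$
For $\g=0$ the last range is $0\le m\le n-1$.
\end{theorem}
\begin{proof}
Let $C_1$ be the span of all $\pa a$ and $a_{(-1)}b$ with $a,b\in V_n$ of positive weight. We have to bound the module $V_n/C_1$. Put
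$$\ell_m=-\frac{f_{(0)}p_{m+1}}{m+1},\qquad T_m=\frac{\pa\ell_{m+1}-\Theta_m}{m+1}.$$
Modulo scalar vectors, $\ell_m=\sum x_i^my_i$ and $T_m=\sum x_i^m(\omega_i+x_i'y_i)$. Since $e_{(0)}\Theta_m$ is a multiple of $\pa p_{m+2}$, the classes of $p_m$, $J_m(a)$ and $T_m$ are highest weight vectors of charge $m$ for $sl_2$. By Proposition \ref{strong} they generate $V_n/C_1$.

First we show that every scalar vector $w=\sum\alpha_ix_i''+\sum\alpha_{ij}x_i'x_j'$ of $V_n$ lies in $C_1$. The invariant one-form $\sum\alpha_idx_i$ is a $P_n$--combination of the $dp_k$. So we may assume that $\alpha_i=0$, and that $\alpha_{ij}=\alpha_{ji}$.

Up to a polynomial, $f_{(2)}w=-4\nu\sum_{i<l}\sum_j(\alpha_{ij}-\alpha_{lj})x_j'/x_{il}$. By (\ref{grV}), $\alpha_{1j}=\alpha_{2j}$ on $x_1=x_2$. So the coefficient of $u'^2$ in $w$ is divisible by $u^2$, and $w$ is regular in the coordinates $u^2,X,x_3,\dots,x_n$. Hence the coefficients of $w$ with respect to the products $p_k'p_l'$ $(k\le l\le n)$ have no pole along $\delta=0$. Thus $w\in C_1$.

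Let $Q(x)=\prod_i(x-x_i)=\sum_kc_kx^k$. The relation $Q(x_i)=0$ shows that $p_m\in C_1$ for $m>n$ and $J_m(a)\in C_1$ for $m\ge n$. For $m\geq n$ it also shows that $\sum_k(c_k)_{(-1)}T_{k+m-n}$ is scalar, so $T_m\in C_1$.

Now write $(Q(s)-Q(t))/(s-t)=\sum\gamma_{kl}s^kt^l$. Modulo scalar vectors,
\begin{align*}
\sum_kk\,(c_k)_{(-1)}T_{k-1}&=\sum_iQ_x(x_i)(\omega_i+x_i'y_i),\\
\sum_k(c_k')_{(-1)}\ell_k&=-\sum_iQ_x(x_i)x_i'y_i,\\
\sum_{k,l,b}(\gamma_{kl})_{(-1)}J_k(b)_{(-1)}J_l(b)&=2(5\nu-6)\sum_iQ_x(x_i)\omega_i.
\end{align*}
The first left-hand side is $nT_{n-1}$ modulo $C_1$, and the other two lie in $C_1$. If $\g\neq0$, then $5\nu\neq6$, and so $T_{n-1}\in C_1$. The multiplet of $p_1$ accounts for the factor $M$.
\end{proof}

For $n=2$ and $\g\ne0$ these are the generators used in \cite{BMPR}.

\section{The associated variety of $V_n$}

Let $X_n=X_{V_n}=\C^2\times X_{\V_n(\g)}$. The inclusion $P_n\subset V_n$ gives a map $X_n\to\C^n/S_n$. We shall show that $X_n$ factorizes away from the small diagonal, and that no component lies over the small diagonal.

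For a partition $\pi$, put $V_\pi=(\bigotimes_IV_I)[\delta_\pi^{-1}]$. Here $I$ runs over the blocks, and $V_I$ is the copy of $V_{|I|}$ in the variables labeled by $I$.

\begin{proposition}\label{factor}
There are isomorphisms of Poisson algebras
$$Z_\pi\otimes_{P_n}R_{V_n}\cong R_{V_\pi}\cong\Bigl(\bigotimes_IR_{V_I}\Bigr)[\delta_\pi^{-1}].$$
\end{proposition}
\begin{proof}
By Lemma \ref{loc}(2), it suffices to prove that $V_\pi=Z_\pi*V_n$, where $*$ is defined by $P_n$.

By Lemma \ref{loc}(3), inverting $\delta_\pi$ commutes with finite intersections. So $V_\pi$ is the intersection of $\F_n^{S_\pi}$ with the $\A_{ij}$ for $i,j$ in the same block. Hence $Z_\pi*V_n\subset V_\pi$.

Let $a\in V_\pi$. For $\psi\in\delta_\pi^NP_\pi$ consider
$$t(\psi)=\sum_{\sigma\in S_n/S_\pi}\sigma(\psi*a).$$
We claim that $t(\psi)\in\A_{12}$ if $N$ is large. A term for which $1$ and $2$ lie in the same block of $\sigma\pi$ belongs to $\A_{12}$. The other terms are paired by the transposition $(12)$. Their sum is a $\C[x]^{(12)}$--combination of vectors $x_{12}^{2N}*w$, where $w$ runs over a finite subset of $\F_n^{(12)}$ which does not depend on $\psi$ or $N$. Since $\OO_n*\A_{12}=\F_n$, we have $\F_n^{(12)}=\A_{12}[x_{12}^{-2}]$. This proves the claim, and so $t(\psi)\in V_n$.

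Let $\sum_s\phi_s\otimes\psi_s\in Z_\pi\otimes_{P_n}Z_\pi$ be the idempotent of the diagonal. Then $\sum_s\phi_s\sigma(\psi_s)$ is $1$ for $\sigma\in S_\pi$ and $0$ otherwise. This remains true if we multiply all $\psi_s$, and divide all $\phi_s$, by the same power of $\delta_\pi$. So we may take $\psi_s\in\delta_\pi^NP_\pi$. Then $a=\sum_s\phi_s*t(\psi_s)\in Z_\pi*V_n$.
\end{proof}

Let $\C^n_{reg}=\operatorname{Spec}\OO_n$. For the partition into points we get
\begin{equation}\label{open}
X_n\cap\{\delta\neq0\}\cong(X_U^n\times T^*\C^n_{reg})/S_n .
\end{equation}
In the coordinates $\xi_i\in X_U$, $x_i$, $y_i$ on this open set, $\Theta_m=0$ and
\begin{equation}\label{CM}
f=-\frac12\sum_iy_i^2+\sum_{i<j}\frac{(\xi_i,\xi_j)}{x_{ij}^2},\qquad J_m(a)=\sum_ix_i^m(a,\xi_i).
\end{equation}

\begin{lemma}\label{nocomp}
For $n\geq2$, the function $\bar e$ does not vanish identically on any irreducible component of $X_{\V_n(\g)}$.
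\end{lemma}
\begin{proof}
Write $\V=\V_n(\g)$. Assume that $\bar e$ lies in a minimal prime $\mathfrak p$ of $R_\V$. Minimal primes are Poisson ideals. So $\mathfrak p$ contains $\bar h$, and hence every element of nonzero charge. There are then $N$ and $g\in\V$ of charge zero, with $g\notin\mathfrak p$, such that $ga^N=0$ in $R_\V$ for each of the finitely many strong generators $a$ of nonzero charge.

We use Levi's lemma \cite{Le}: if $a^N=0$ in a commutative differential algebra, then a monomial of degree $d$ in $a,a',\dots$ vanishes unless it contains at least $d^2/N-d$ derivatives. We apply it to $(\bigoplus_jF^j\V/F^{j+1}\V)[g^{-1}]$.

A monomial of charge $2m$ has degree at least $\epsilon m$ in one of the charged generators, where $\epsilon>0$ is fixed. So for large $m$, the part of charge $2m$ is zero for all $j\le2m$. Consequently
$$g_{(-1)}^k\bar e_{(-1)}^m\mathbf 1\in F^{2m+1}\V\qquad\text{for some }k.$$

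Choose a point $\zeta$ of the component with $\zeta(g)\neq0$, and rescale $g$ so that $\zeta(g)=1$. Regard $\zeta$ as a functional on $\V$ which kills $F^1\V$. Then $\varphi=\zeta\circ\bar f_{(1)}^m$ kills $F^{2m+1}\V$.

We have $\zeta\circ(g_{(-1)}-1)=0$, and a commutator with $g_{(-1)}$ lowers the index of a mode. After $2m+1$ such commutators, $\bar f_{(1)}^m$ becomes an operator with image in $F^1\V$. So $\varphi\circ(g_{(-1)}-1)^{2m+1}=0$. Since the polynomials $t^k$ and $(t-1)^{2m+1}$ are coprime, $\varphi(\bar e_{(-1)}^m\mathbf 1)=0$. But
$$\bar f_{(1)}^m\bar e_{(-1)}^m\mathbf 1=m!\prod_{j=0}^{m-1}(k_{sl_2}-j)\,\mathbf 1\neq0,$$
because $k_{sl_2}<0$. This is a contradiction.
\end{proof}

\begin{theorem}\label{variety}
The vertex algebra $\V_n(\g)$ is quasi-lisse. Its associated variety is irreducible, of dimension $n(\dim X_U+2)-2$. The ring $\C[X_n]$ is the ring of functions on (\ref{open}) generated by the images of $p_m$ and $J_m(a)$ under the powers of $\{f,\cdot\}$.
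\end{theorem}
\begin{proof}
We use induction on $n$. The case $n=1$ follows from (U1) and (U2).

Every point of $\C^n/S_n$ outside the small diagonal lies in the image of $\operatorname{Spec}Z_\pi$ for some $\pi$ with two blocks. By Proposition \ref{factor} and induction, (\ref{open}) is dense in the part of $X_n$ over these points, and this part has finitely many symplectic leaves. Over the small diagonal $\bar e=e-p_1^2/2n$ vanishes. So by Lemma \ref{nocomp}, the irreducible variety (\ref{open}) is dense in $X_n$. The description of $\C[X_n]$ now follows from Proposition \ref{strong}.

It remains to show that a closed Poisson subvariety $X'\subset X_{\V_n(\g)}$ on which $\bar e=0$ is at most a point. The action of $sl_2$ on $X'$ is trivial, so all nontrivial multiplets vanish on it. Hence $\C[X']$ is generated by the $J_0(a)$. If $\g=0$ we are done.

Otherwise let $E\in\g$ be a highest root vector, so that $[E,[E,b]]=-2(E,b)E$. From (\ref{CM}) we get
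$$\{J_1(E),\{f,J_1(E)\}\}=\sum_iE_i^2+2\sum_{i<j}E_iE_j=J_0(E)^2.$$
For $\bar J=J_1(E)-p_1J_0(E)/n\in\V_n(\g)$ this gives
$$\{\bar J,\{\bar f,\bar J\}\}=(1-1/n)J_0(E)^2.$$
Since $\bar J$ vanishes on $X'$, so does $J_0(E)$. As $X'$ is $\g$--stable, all $J_0(a)$ vanish on it.
\end{proof}

\section{Connection with instanton moduli spaces}

For $N\ge2$ consider quadruples $(\mathsf A,\mathsf B,\mathsf I,\mathsf J)$, where $\mathsf A,\mathsf B\in gl_n$, $\mathsf I:\C^N\to\C^n$ and $\mathsf J:\C^n\to\C^N$. The moduli space of $n$ framed $SU(N)$--instantons is the reduced ADHM variety
$$\mathfrak M(N,n)=\{[\mathsf A,\mathsf B]+\mathsf{IJ}=0\}/\!\!/GL_n.$$
Its centered part is given by $\tr\mathsf A=\tr\mathsf B=0$. For $H_0$ the relevant space is $(\C^2)^n/S_n$, and its centered part consists of the configurations with sum zero.

\begin{theorem}\label{higgs}
There are isomorphisms of Poisson varieties
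$$X_n\cong(\C^2)^n/S_n\quad(\g=0),\qquad X_n\cong\mathfrak M(N,n)\quad(\g=sl_N,\ N=2,3).$$
They identify $X_{\V_n(\g)}$ with the centered part.
\end{theorem}
\begin{proof}
For $\g=0$, Theorem \ref{variety} says that $\C[X_n]$ is generated by the polarized power sums $\sum x_i^ky_i^l$. By Weyl's theorem these generate all $S_n$--invariants.

Let $\g=sl_N$. The variety $\mathfrak M(N,n)$ is irreducible \cite{CB}. Its coordinate ring is generated by the traces of words $w$ in $\mathsf A,\mathsf B$ and by the entries of the matrices $\mathsf Jw\mathsf I$ \cite{Lu}. The defining equation allows us to symmetrize these words, by induction on their length. So the ring is generated by the images of $\tr\mathsf A^m$ and $\mathsf{JA}^m\mathsf I$ under the powers of $\{-\frac12\tr\mathsf B^2,\cdot\}$. The matrices $\mathsf{JA}^m\mathsf I$ are traceless.

On the open set where $\mathsf A$ has distinct eigenvalues we use the standard reduction to the spin Calogero--Moser system (cf. \cite{GH}). Take $\mathsf A=\operatorname{diag}(x_i)$. Then
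$$(\mathsf{IJ})_{ii}=0,\qquad\mathsf B_{ij}=-(\mathsf{IJ})_{ij}/x_{ij}\quad(i\ne j).$$
Put $y_i=\mathsf B_{ii}$. Let $\xi_i$ be the product of the $i$-th column of $\mathsf J$ and the $i$-th row of $\mathsf I$, with the common sign for which $\sum\xi_i$ is the moment map of $SL_N$. It is nilpotent of rank at most one.

This identifies the open set with (\ref{open}) as a Poisson variety. The functions $\tr\mathsf A^m$, $\pm\tr(a\,\mathsf{JA}^m\mathsf I)$ and $-\frac12\tr\mathsf B^2$ become $p_m$, $J_m(a)$ and $f$. By Theorem \ref{variety} the two coordinate rings coincide. Finally, $p_1$ and $q_1$ become $\tr\mathsf A$ and $\tr\mathsf B$.
\end{proof}

\section{Generalizations and future work}

For the remaining Lie algebras, $X_n$ has the dimension and the factorization property of the Uhlenbeck space \cite{BFG}. What is missing is an identification of (\ref{CM}) with the corresponding functions on that space.

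\begin{conjecture}
For $\g=G_2,D_4,F_4,E_6,E_7,E_8$, the variety $X_n$ is the Uhlenbeck space of instanton number $n$. For $D_4,E_6,E_7,E_8$, the vertex algebra $V_n$ is isomorphic to the corresponding algebra defined by BRST cohomology in \cite{B+} and \cite{Ar2}.
\end{conjecture}

The embedding $V_n\subset\F_n$ turns every $\F_n$--module into a $V_n$--module. It would be interesting to use this, as in \cite{A1}, to construct relaxed and logarithmic modules for $\V_n(\g)$. We have also not computed the character of $\V_n(\g)$.

\begin{thebibliography}{BMPR}

\bibitem[A1]{A1} D. Adamovi\'c, A realization of certain modules for the $N=4$ superconformal algebra and the affine Lie algebra $A_2^{(1)}$, Transform. Groups 21 (2016), 299--327.

\bibitem[A2]{A2} D. Adamovi\'c, Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, Comm. Math. Phys. 366 (2019), 1025--1067.

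\bibitem[AT]{AT} O. Aharony and Y. Tachikawa, A holographic computation of the central charges of $d=4$, $N=2$ SCFTs, JHEP 01 (2008), 037.

\bibitem[Ar1]{Ar1} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, Math. Z. 270 (2012), 559--575.

\bibitem[Ar2]{Ar2} T. Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties, arXiv:1811.01577.

\bibitem[ADS]{ADS} T. Arakawa, X. Dai and B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

\bibitem[AK]{AK} T. Arakawa and K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, Progr. Math. 326, Birkh\"auser, 2018, 41--57.

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara and S. M\"oller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, arXiv:2309.17308.

\bibitem[AM]{AM} T. Arakawa and A. Moreau, Joseph ideals and lisse minimal $W$-algebras, J. Inst. Math. Jussieu 17 (2018), 397--417.

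\bibitem[B+]{B+} C. Beem, M. Lemos, P. Liendo, W. Peelaers, L. Rastelli and B. van Rees, Infinite chiral symmetry in four dimensions, Comm. Math. Phys. 336 (2015), 1359--1433.

\bibitem[BMPR]{BMPR} C. Beem, C. Meneghelli, W. Peelaers and L. Rastelli, VOAs and rank-two instanton SCFTs, Comm. Math. Phys. 377 (2020), 2553--2578.

\bibitem[BMR]{BMR} C. Beem, C. Meneghelli and L. Rastelli, Free field realizations from the Higgs branch, JHEP 09 (2019), 058.

\bibitem[BR]{BR} C. Beem and L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations, JHEP 08 (2018), 114.

\bibitem[BoMR]{BoMR} F. Bonetti, C. Meneghelli and L. Rastelli, VOAs labelled by complex reflection groups and $4d$ SCFTs, JHEP 05 (2019), 155.

\bibitem[BFG]{BFG} A. Braverman, M. Finkelberg and D. Gaitsgory, Uhlenbeck spaces via affine Lie algebras, Progr. Math. 244, Birkh\"auser, 2006, 17--135.

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018), 1071--1147.

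\bibitem[CSYZ]{CSYZ} I. Coman, M. Shim, M. Yamazaki and Y. Zhou, Chiralization of quiver varieties, arXiv:2606.23807.

\bibitem[CB]{CB} W. Crawley-Boevey, Decomposition of Marsden--Weinstein reductions for representations of quivers, Compositio Math. 130 (2002), 225--239.

\bibitem[DM]{DM} C. Dong and G. Mason, On quantum Galois theory, Duke Math. J. 86 (1997), 305--321.

\bibitem[GH]{GH} J. Gibbons and T. Hermsen, A generalisation of the Calogero--Moser system, Physica D 11 (1984), 337--348.

\bibitem[K]{K} V. Kac, Vertex algebras for beginners, 2nd ed., Amer. Math. Soc., 1998.

\bibitem[Le]{Le} H. Levi, On the structure of differential polynomials and on their theory of ideals, Trans. Amer. Math. Soc. 51 (1942), 532--568.

\bibitem[Li1]{Li1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994), 279--297.

\bibitem[Li2]{Li2} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005), 391--411.

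\bibitem[Lu]{Lu} G. Lusztig, On quiver varieties, Adv. Math. 136 (1998), 141--182.

\bibitem[MSV]{MSV} F. Malikov, V. Schechtman and A. Vaintrob, Chiral de Rham complex, Comm. Math. Phys. 204 (1999), 439--473.

\bibitem[P]{P} O. Per\v se, Vertex operator algebras associated to certain admissible modules for affine Lie algebras of type $A$, Glas. Mat. 43 (2008), 41--57.

\end{thebibliography}

\end{document}
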